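# Smooth projective schemes over ℤ of every Kodaira dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge5$ we construct a smooth projective compactification of $M_{1,n}$ over $\mathbb Z$ that is a scheme. This gives smooth projective schemes over $\mathbb Z$ of every non-negative Kodaira dimension, and realizes every cuspidal eigenform of level one in the cohomology of such a scheme. Using Abhyankar's lemma at the prime 2, we also show that no such compactification can have a normal crossings boundary.

## 1. Introduction

### Previous results

Which smooth projective schemes over $\mathbb Z$ exist? The question goes back to Shafarevich and Grothendieck; see [Ma, p. 242] and [Sc].

Fontaine [Fo] and Abrashkin [Ab] proved that the generic fibre has $h^{p,q}=0$ whenever $p\ne q$ and $p+q\le3$. This excludes curves of positive genus, abelian varieties and K3 surfaces. Schröer [Sc] excluded Enriques surfaces.

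The known examples are surveyed by Bernasconi, Martin and Patakfalvi [BMP]. They are built from flag varieties, toric varieties, Hilbert schemes of points on rational surfaces and certain Fano varieties, and all have Kodaira dimension $-\infty$. The following is stated as open in [BMP, §1].

> **Question.** Is there a smooth projective scheme over $\mathbb Z$ (of positive relative dimension) with non-negative Kodaira dimension?

Examples are classical if one allows stacks or inverts primes. The stacks $\overline{\mathcal M}_{g,n}$ are smooth and proper over $\mathbb Z$ [Kn], but in general they have wild stabilizers and singular coarse spaces. Deligne's smooth Kuga–Sato varieties [De1] are defined over $\mathbb Z[1/N]$ with $N\ge3$. Smyth's compactifications $\overline{\mathcal M}_{1,n}(m)$, which are smooth for $m\le5$, are constructed over $\mathbb Z[1/6]$ [Sm]. Lekili and Polishchuk [LP] constructed a projective compactification of $M_{1,n}$ over $\mathbb Z$, but it is singular for $n\ge7$.

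### New results

Let $M_{g,n}$ be the moduli stack over $\mathbb Z$ of smooth $n$-pointed curves of genus $g$. It is a scheme when $n>2g+2$.

**Theorem A.** *For every $n\ge5$ there is a smooth projective scheme $X_n$ over $\mathbb Z$, of relative dimension $n$, that contains $M_{1,n}$ as an open subscheme dense in every fibre. Its étale fundamental group is trivial.*

This answers the Question, as the first part of the corollary shows.

**Corollary B.**

1. *The generic fibre of $X_{11}$ has Kodaira dimension $0$. For all $\kappa\ge1$ and $d\ge12\kappa$ there is a smooth projective scheme over $\mathbb Z$ whose generic fibre is geometrically connected of dimension $d$ and Kodaira dimension $\kappa$.*
2. *The $\ell$-adic representation of any cuspidal eigenform of level one and weight $k$ is a subquotient of $H^{k-1}(X_{k-1,\overline{\mathbb Q}},\overline{\mathbb Q}_\ell)$. In particular, Ramanujan's $\Delta$ occurs in $H^{11}(X_{11})$. Moreover $h^{11,0}(X_{11,\mathbb C})\neq0$, and $\#X_{11}(\mathbb F_q)$ is not a polynomial in $q$.*

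Thus a variety over $\mathbb Q$ with a smooth projective model over $\mathbb Z$ need not be uniruled, and its cohomology need not be of Tate type. The standard conjectures on motives and automorphic forms, with the classification of Chenevier–Lannes [CL], predict that 11 is the least dimension in which non-Tate cohomology can occur (see [Pa, §4]). We do not settle the Question for surfaces, and our examples are not of general type.

### Method

Theorem C below rests on the principle used by Yamaguchi [Y], which goes back to T. Saito: *inertia along a horizontal divisor has order prime to $p$ as soon as the divisor has one normal crossings point in characteristic $p$.* We apply it to moduli of curves.

**Theorem C.** *Let $g\ge1$ and $n>2g+2$.*

1. *The scheme $M_{g,n}$ has no nontrivial connected finite étale cover.*
2. *No nonempty open subscheme of $M_{g,n}\otimes\mathbb Z_{(2)}$ is the complement of a horizontal normal crossings divisor in a regular proper $\mathbb Z_{(2)}$-scheme.*

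Part 1 is a direct extension of the genus zero example in [Y]. It rules out removing stabilizers by level structures. Part 2 rules out a log resolution of the coarse space. So a smooth model must keep a badly singular boundary.

For Theorem A, we start from the space of [LP], keep its cuspidal and tacnodal curves, and blow up only where the total space is not smooth. Each of its singularities turns out to be a cone over an earlier member of the same sequence of spaces, uniformly over $\mathbb Z$. They can then be resolved by induction in all characteristics at once.

Theorem C gives simple connectedness. The proof of smoothness in §§3–4 is logically independent of it. The stratification by elliptic $m$-fold points is due to Smyth [Sm], and related sequences of blow-ups in genus one appear in [VZ] and [BD].

## 2. The obstruction at the prime 2

A divisor is *horizontal* if each of its components dominates $\operatorname{Spec}\mathbb Z$. The following consequence of Abhyankar's lemma [SGA1, XIII, 5.2] and purity is [Y, Lemma 1.2 and Proposition 1.3].

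**Lemma 2.1.** *Let $Y$ be a connected regular Noetherian scheme, $D$ a horizontal divisor on $Y$, and $U=Y\setminus D$.*

(a) *Suppose a component $E$ of $D$ contains a point of residue characteristic $p$ at which $D$ has normal crossings. Then the inertia group of $E$ has order prime to $p$ in every finite quotient of $\pi_1(U)$.*

(b) *If this hypothesis holds for every $E$ and every $p$, then $\pi_1(U)\to\pi_1(Y)$ is an isomorphism.*

**Proof of Theorem C(1).** Let $N\subset\overline{\mathcal M}_{g,n}$ be the open substack of irreducible curves with at most one node. A nontrivial automorphism of a smooth curve of genus $h$ has at most $2h+2$ fixed points. So the pointed curves in $N$ have no nontrivial automorphisms, and $N$ is an open subscheme of the coarse moduli scheme.

The divisor $D=N\setminus M_{g,n}$ is irreducible, and it is smooth and surjective over $\mathbb Z$. Lemma 2.1(b) gives $\pi_1(M_{g,n})=\pi_1(N)$.

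The fundamental group of $M_{g,n}(\mathbb C)$ is the pure mapping class group. For $g\ge1$ it is generated by Dehn twists about nonseparating curves [FM, Chapter 4]. These are loops around $D$, so $N(\mathbb C)$ is simply connected.

Since $N$ is smooth and surjective over $\mathbb Z$ with geometrically connected generic fibre, the sequence
$$\pi_1(N_{\overline{\mathbb Q}})\to\pi_1(N)\to\pi_1(\operatorname{Spec}\mathbb Z)$$
is exact [KL, Lemma 2]. The last group is trivial by Minkowski's theorem. Hence $\pi_1(N)=1$. ∎

**Proof of Theorem C(2).** Suppose $U=Y\setminus D$ is such an open subscheme. The 3-torsion of the universal Jacobian gives a representation $\rho:\pi_1(U)\to\mathrm{GL}_{2g}(\mathbb F_3)$. By properness, every component of $D$ meets the fibre at 2. By Lemma 2.1(a), the image under $\rho$ of its inertia group has odd order.

Put $K=\mathbb C((t))$. We claim that for every $u\in U(K)$, the image of $\operatorname{Gal}(\overline K/K)$ under $\rho$ has odd order.

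By properness, $u$ extends to a morphism $\operatorname{Spec}\mathbb C[[t]]\to Y$. This factors through a strict localization $Y'$ of $Y$ of residue characteristic zero. By Abhyankar's lemma, $\pi_1(Y'\times_YU)$ is abelian and is topologically generated by the inertia groups of the branches of $D$. Its image under $\rho$ therefore has odd order, which proves the claim.

Now choose a squarefree $f\in\mathbb C[x]$ of degree $2g+1$ with $f(0)=0$. Let $C/K$ be the smooth projective curve given by $ty^2=f(x)$. For each $a\in\mathbb C$, Hensel's lemma solves $f(x)=ta^2$ in $t\mathbb C[[t]]$. So $C(K)$ is infinite, and choosing $n$ distinct points gives $u_0\in M_{g,n}(K)$.

The curve $C$ is the hyperelliptic twist of a constant curve by $K(\sqrt t)$. Hence Galois acts on $\operatorname{Jac}(C)[3]$ with image $\{\pm1\}$. By Krasner's lemma, the image has order 2 for every $u$ in some $t$-adic neighbourhood of $u_0$. This neighbourhood is Zariski dense because $M_{g,n,K}$ is smooth and irreducible. It therefore meets $U(K)$, contradicting the claim. ∎

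## 3. The Lekili–Polishchuk cones

Fix $n\ge5$. Consider the stack over $\mathbb Z$ of tuples $(C\to S,p_1,\dots,p_n,\omega)$, where:

- $C\to S$ is a flat, proper, finitely presented family whose geometric fibres are reduced connected curves of arithmetic genus one;
- the $p_i$ are disjoint sections contained in the smooth locus;
- on every geometric fibre, $h^0(\mathcal O(p_i))=1$ for all $i$, and $\mathcal O(\sum p_i)$ is ample, that is, every component contains a marked point;
- $\omega$ generates the Hodge line bundle, the direct image of $\omega_{C/S}$.

We use the following results, all valid over $\mathbb Z$.

**Theorem 3.1** ([LP, Lemma 1.1.1, Proposition 1.1.5, Corollary 1.1.6, Theorem 1.4.2]).

(a) *This stack is an affine scheme $U_n=\operatorname{Spec}A_n$ of finite type over $\mathbb Z$. We have $U_5\cong\mathbb A^6_{\mathbb Z}$, and $U_{n+1}$ is isomorphic to the complement of the marked sections in the universal curve over $U_n$.*

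(b) *The form $\omega$ does not vanish at any $p_i$. For $2\le i\le n$ there is a unique $x_i\in H^0(C,\mathcal O(p_1+p_i))$ with $\operatorname{Res}_{p_1}(x_i\omega)=1$, normalized by*
$$x_i(p_3)=0\quad(i\neq3),\qquad x_3(p_2)=0.\tag{1}$$
*The functions $x_2,\dots,x_n$ embed $C\setminus\{p_1,\dots,p_n\}$ as a closed subscheme of $\mathbb A^{n-1}_S$.*

(c) *Rescaling $\omega$ defines a grading on $A_n$ with degree zero part $\mathbb Z$. The ring $A_n$ is generated by the degree one elements $c_{ij}=x_i(p_j)$, where $i,j\ge2$ and $i\ne j$.*

(d) *Let $o_n\cong\operatorname{Spec}\mathbb Z$ be the vertex, defined by the vanishing of all $c_{ij}$. For every field $k$, the tangent space of $U_{n,k}$ at the vertex has dimension $\binom{n-1}{2}$.*

Put $V_n=\operatorname{Proj}A_n$. By (c), $V_n$ is projective over $\mathbb Z$, and $U_n\setminus o_n\to V_n$ is a $\mathbb G_m$-torsor.

**Lemma 3.2.** *The geometric fibres of $U_n\to\operatorname{Spec}\mathbb Z$ are irreducible of dimension $n+1$. The scheme $M_{1,n}$ is open in $V_n$ and dense in every fibre.*

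*Proof.* Let $k$ be an algebraically closed field. Smooth curves form a nonempty open subset of $U_{n,k}$. So if $U_{n,k}$ is irreducible, the generic fibre of the flat morphism $U_{n+1,k}\to U_{n,k}$ is an irreducible curve. The first assertion follows by induction from $U_{5,k}=\mathbb A^6_k$.

The locus of smooth curves in $U_n$ is a $\mathbb G_m$-torsor over $M_{1,n}$, so it avoids the fixed section $o_n$. Taking the quotient by $\mathbb G_m$ gives the second assertion. ∎

The next two lemmas describe $U_n$ away from its vertex.

**Lemma 3.3.** *Let $n\ge6$, and let $u$ be a geometric point of $U_n$ whose curve has fewer than $n$ irreducible components. Then some open neighbourhood of $u$ admits a smooth morphism to $U_{n-1}$.*

*Proof.* Some component carries two marked points. After renumbering, $\mathcal O(p_1+\dots+p_{n-1})$ is ample on the curve of $u$. Let $W\subset U_n$ be the open subscheme over which this line bundle is relatively ample. Forgetting $p_n$, without changing the curve, defines a morphism $W\to U_{n-1}$.

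A lift of a point of $U_{n-1}$ to $W$ is a section $p_n$ of the smooth locus of the curve that is disjoint from $p_1,\dots,p_{n-1}$ and satisfies $h^0(\mathcal O(p_n))=1$ on every geometric fibre. Both conditions are open. So $W$ is an open subscheme of the relative smooth locus of the universal curve over $U_{n-1}$. ∎

**Lemma 3.4.** *Let $u$ be a geometric point of $U_n$ whose curve $C$ has $n$ irreducible components. Then either $u\in o_n$, or $U_n$ is smooth over $\mathbb Z$ at $u$.*

*Proof.* Each component contains exactly one marked point. Let $C_j$ be the component containing $p_j$, and put $L_j=C_j\setminus\{p_j\}\subset\mathbb A^{n-1}$.

Let $j\ge2$. For $i\ne j$, the function $x_i$ is regular on the proper curve $C_j$, so it equals the constant $c_{ij}$ there. Thus $L_j$ is a line parallel to the coordinate vector $e_j$.

On $C_1$, each difference $x_i-x_j$ is regular, because the poles at $p_1$ cancel. Thus $L_1$ is a line parallel to $e_1:=e_2+\dots+e_n$. In every characteristic, any $n-1$ of the vectors $e_1,\dots,e_n$ are linearly independent.

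*Case 1: all $n$ lines pass through one point $(a_2,\dots,a_n)$.* Then $c_{ij}=a_i$ for all $j\ge2$ with $j\ne i$. By (1), every $a_i$ is zero. Hence all $c_{ij}$ vanish, and $u\in o_n$.

*Case 2: no point lies on all $n$ lines.* Then the lines through any given point have independent directions. Since $C$ is reduced, each of its singularities is a union of coordinate axes.

Let $\Gamma$ be the bipartite incidence graph of components and singular points. It is connected, and the normalization sequence of $C$ gives
$$b_1(\Gamma)=h^1(C,\mathcal O_C)=1.$$
The unique cycle of $\Gamma$ determines a closed polygon whose sides are nonzero vectors along distinct lines $L_j$. These vectors sum to zero, so all $n$ lines occur in the cycle. Any further incidence or further singular point would create a second cycle.

Thus $C$ is a nodal $n$-gon with one marked point on each side, which is a Deligne–Mumford stable curve. Stability is an open condition. So a neighbourhood of $u$ in $U_n$ is a $\mathbb G_m$-torsor over an open substack of $\overline{\mathcal M}_{1,n}$, and this stack is smooth over $\mathbb Z$ [Kn]. ∎

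## 4. Resolution over ℤ

All schemes in this section are of finite type over $\mathbb Z$.

**Definition.** Let $m\ge5$. A scheme $Y$ has *type $\le m$* if it is covered by the images of smooth morphisms $W\to Y$, called *charts*, such that each $W$ either is smooth over $\mathbb Z$ or admits a smooth morphism to some $U_l$ with $6\le l\le m$.

Type $\le5$ is equivalent to smoothness over $\mathbb Z$. If $Y'\to Y$ is smooth and $Y$ has type $\le m$, then so does $Y'$. The converse holds if $Y'\to Y$ is also surjective.

**Lemma 4.1.** *For $m\ge6$, the schemes $U_m\setminus o_m$, $V_m$ and $\operatorname{Bl}_{o_m}U_m$ have type $\le m-1$.*

*Proof.* For $U_m\setminus o_m$ this follows from Lemmas 3.3 and 3.4; when $m=6$, we also use that $U_5$ is smooth over $\mathbb Z$. The morphism $U_m\setminus o_m\to V_m$ is smooth and surjective, which gives the claim for $V_m$.

Since $A_m$ is generated in degree one, $\operatorname{Bl}_{o_m}U_m$ is the total space of $\mathcal O_{V_m}(-1)$, and its exceptional divisor is the zero section. In particular, it is smooth over $V_m$. ∎

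**Proposition 4.2.** *Let $Y$ have type $\le m$, where $m\ge6$. There is a closed subscheme $Z\subset Y$, disjoint from the smooth locus of $Y/\mathbb Z$, such that $\operatorname{Bl}_ZY$ has type $\le m-1$. Moreover, $Y\setminus Z$ is dense in every fibre of $\operatorname{Bl}_ZY\to\operatorname{Spec}\mathbb Z$.*

*Proof.* **Step 1: an invariant.** For a point $y\in Y$ over $s\in\operatorname{Spec}\mathbb Z$, put
$$\varepsilon(y)=\dim_{k(y)}\bigl(\Omega_{Y/\mathbb Z}\otimes k(y)\bigr)-\dim_yY_s,$$
where $\dim_yY_s$ is the largest dimension of a component of $Y_s$ through $y$. Under a smooth morphism of relative dimension $r$, both terms increase by $r$. So $\varepsilon$ is invariant under smooth morphisms, and it vanishes on the smooth locus.

By Theorem 3.1(d) and Lemma 3.2, its value at every point of $o_l\subset U_l$ is
$$\varepsilon_l=\binom{l-1}{2}-(l+1)=\frac{l(l-5)}2 .$$
This value does not depend on the characteristic, and $0=\varepsilon_5<\varepsilon_6<\cdots$.

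By induction on $l$, using Lemma 4.1, we have $\varepsilon\le\varepsilon_l$ on every scheme of type $\le l$. In particular, $\varepsilon\le\varepsilon_{m-1}$ on $U_m\setminus o_m$.

**Step 2: the centre.** Let $Z=\{y\in Y:\varepsilon(y)=\varepsilon_m\}$. It is disjoint from the smooth locus.

In a chart $W$ with a smooth morphism to $U_m$, the preimage of $Z$ equals the preimage of $o_m$. Every other chart has type $\le m-1$, and there the preimage of $Z$ is empty. Smooth morphisms are open and the charts cover $Y$, so $Z$ is closed. Give it the reduced structure.

For a chart of the first kind, the closed subschemes $Z\times_YW$ and $o_m\times_{U_m}W$ of $W$ have the same support. Both are reduced, being smooth over reduced schemes. Hence they are equal.

**Step 3: the blow-up.** Blowing up commutes with flat base change. For a chart of the first kind, this gives
$$(\operatorname{Bl}_ZY)\times_YW\;\cong\;(\operatorname{Bl}_{o_m}U_m)\times_{U_m}W .$$
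The right side is smooth over $\operatorname{Bl}_{o_m}U_m$, so it has type $\le m-1$ by Lemma 4.1. The other charts are unchanged by the blow-up. Hence $\operatorname{Bl}_ZY$ has type $\le m-1$.

In the displayed charts, the exceptional divisor is a smooth pullback of the zero section of a line bundle. Its complement is therefore dense in every fibre over $\operatorname{Spec}\mathbb Z$. ∎

**Proof of Theorem A.** Take $X_5=V_5$, which is smooth because $U_5$ is.

For $n\ge6$, the projective scheme $V_n$ has type $\le n-1$ by Lemma 4.1. Apply Proposition 4.2 successively for $m=n-1,n-2,\dots,6$. After these $n-6$ blow-ups we obtain a projective scheme $X_n$ of type $\le5$. It is therefore smooth over $\mathbb Z$.

The open subscheme $M_{1,n}\subset V_n$ is smooth over $\mathbb Z$, so it avoids all the centres. It is dense in every fibre of $X_n$ by Lemma 3.2 and Proposition 4.2. In particular, the fibres of $X_n$ are geometrically irreducible of dimension $n$.

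Finally, $X_n$ is connected and normal, so $\pi_1(X_n)$ is a quotient of $\pi_1(M_{1,n})$. The latter is trivial by Theorem C(1). ∎

For example, $X_{11}$ is obtained from $V_{11}\subset\mathbb P^{44}_{\mathbb Z}$ by five blow-ups. By Theorem C(2), no regular proper model has $M_{1,n}$ as the complement of a horizontal normal crossings divisor, so Theorem A cannot be improved in that respect.

## 5. Proof of Corollary B

**Part 1.** Bini and Fontanari [BF] proved that a smooth projective complex variety birational to $M_{1,n}$ has Kodaira dimension $0$ for $n=11$ and $1$ for $n\ge12$. This applies to $X_{n,\mathbb C}$. Kodaira dimension is additive in products, so
$$X_{12}^{\,\kappa-1}\times_{\mathbb Z}X_{d-12(\kappa-1)}$$
has relative dimension $d$ and Kodaira dimension $\kappa$.

**Part 2.** Put $n=k-1$, and let $\pi:\mathcal E\to M_{1,1,\mathbb Q}$ be the universal elliptic curve. Let $P$ be the parabolic cohomology of $\operatorname{Sym}^{n-1}R^1\pi_*\mathbb Q$. We use the following facts, due to Eichler, Shimura and Deligne [De1].

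- $P$ embeds in $H^n$ of the fibre power $\mathcal E^{n-1}$, compatibly with Hodge structures and with the Galois action on $\ell$-adic cohomology.
- $P$ is pure of Hodge type $\{(n,0),(0,n)\}$, and $P^{n,0}\cong S_k(\mathrm{SL}_2(\mathbb Z))$.
- $P\otimes\overline{\mathbb Q}_\ell$ is the sum of the representations attached to the normalized eigenforms in $S_k(\mathrm{SL}_2(\mathbb Z))$.

The scheme $M_{1,n,\mathbb Q}$ is a dense open substack of the smooth stack $\mathcal E^{n-1}$. The kernel of restriction to it is the image of cohomology with supports in a closed substack of positive codimension. All Hodge types $(a,b)$ of this kernel have $a,b\ge1$. Hence $P$ injects into $H^n(M_{1,n}(\mathbb C),\mathbb Q)$, and its image lies in the weight subspace $W_n$.

For any smooth compactification, $W_nH^n$ is the image of $H^n$ of the compactification [De2, 3.2.17]. So $P$ is a subquotient of $H^n(X_n(\mathbb C),\mathbb Q)$ as a Hodge structure. The restriction maps come from morphisms over $\mathbb Q$, so the same holds for the $\ell$-adic Galois representations.

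For $k=12$ this gives the representation of $\Delta$ and shows that $h^{11,0}(X_{11,\mathbb C})\ne0$. This alone answers the Question, independently of [BF].

Finally, a smooth projective scheme over $\mathbb Z$ whose point count is a polynomial in $q$ has $h^{a,b}=0$ for $a\neq b$ [Ka]. So $\#X_{11}(\mathbb F_q)$ is not a polynomial in $q$. ∎
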